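\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cas}{\operatorname{Cas}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\epsilon}

\title{Singularities of Ricci flow and the topology of necks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

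\begin{abstract}
We prove a canonical neighborhood theorem for cylindrical singularities of Ricci flow whose cross-section is topologically essential. It holds in every dimension, for any number of Euclidean factors, and with no assumption on the sign of the curvature or on the rate of blowup. If at one time a region is close to a cylinder and its cross-section does not bound, then the region is covered by necks for as long as the flow is smooth. There the flow is Type I with the sharp constant, and every blowup is the cylinder. This covers every $\RR^{n-2}\times\RP^2$ singularity and every bubble sheet $\RR^{n-2}\times\Sp^2$ whose sphere is not null-homotopic.

Without any topological assumption, we show that a cylindrical singularity either has such a neighborhood or is of Type II and is approached by necks that are capped off. The proof combines a degree argument for heat coordinates, a sharp bound for the lifespan of a neck, and an inequality of Hamilton--Ivey type for the mixed curvature. It uses no global gauge.
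\end{abstract}

\maketitle

\section{Introduction}

Shortly before a cylindrical singularity forms in a Ricci flow, a large piece of the manifold looks like $\RR^k\times\Sp^m$. Such a piece is called a neck.
\begin{itemize}
\item Does a neck stay a neck for as long as the flow is smooth?
\end{itemize}
Rigidity of cylinders and uniqueness of blowups answer this at the singular point itself, on the scale $\sqrt{T-t}$. They do not describe nearby points on smaller scales. The obstacle is that the question is not local:
\begin{itemize}
\item A region of unknown geometry can enter the neck from outside at arbitrarily high speed.
\end{itemize}
We will show that this can happen only if the cross-section of the neck bounds.

\subsection{Why do canonical neighborhoods matter?}
To continue a flow past a singularity, one needs a model for every point of high curvature. In dimension three this is Perelman's canonical neighborhood theorem, \cite{P1}. It rests on the Hamilton--Ivey estimate, \cite{H2,I}, which forces blowups to have nonnegative curvature. No such estimate holds for general flows in dimension four and above.

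The expected prevalent singularities in higher dimensions are cylinders, beginning with the bubble sheets $\RR^{n-2}\times\Sp^2$ and $\RR^{n-2}\times\RP^2$. Colding and Minicozzi proved that cylinders are strongly rigid among shrinkers, \cite{CM1}. The next problem is to describe a full neighborhood of such a singularity.

Fix $k\geq1$ and $m\geq2$, and set $n=k+m$. Let $N=\Sp^m/\Gamma$ be a spherical space form with $\Ric=\frac12\,g_N$. The shrinking cylinder is
\begin{equation}
\bar g_t=g_{\RR^k}+\tau\,g_N\quad\text{on }\RR^k\times N\,,\qquad \tau=-t>0\,.
\end{equation}
Throughout, a \emph{flow} is a Ricci flow on a connected $n$-manifold $M$ that is complete and has bounded curvature on compact time intervals. Constants may depend on $k$ and $N$. Where the scalar curvature $S$ is positive, set
\begin{equation}
\ell=\frac{m}{2\,S}\,.
\end{equation}
On the cylinder, $\ell$ is the time left until extinction. Let $\cC_\ell$ be the $O(n)$-orbit of the curvature tensor of $\bar g_{-\ell}$, and let $\cC=\bigcup_{\ell>0}\cC_\ell$.

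A point $(p,t)$ is the \emph{center of an $\eps$-neck} if there is an embedding $\psi:B^k_{1/\eps}\times N\to M$ so that $\ell(p,t)^{-1}\,\psi^*g_t$ is $\eps$-close to $\bar g_{-1}$ in $C^{\lfloor1/\eps\rfloor}$ and $p$ lies on the \emph{cross-section} $\Sigma=\psi(\{0\}\times N)$.

We say that $\Sigma$ \emph{bounds} if $\Sigma\times\{0\}$ is the boundary of a compact submanifold of $M\times[0,\infty)$ with trivial normal bundle. The neck is \emph{essential} if $\Sigma$ does not bound or, more generally, if $\Sigma$ lifts homeomorphically to a covering of $M$ in which it does not bound. This depends only on the isotopy class of $\Sigma$. A neck is essential in each of the following cases:
\begin{itemize}
\item $[\Sigma]\ne0$ in $H_m(M;\ZZ_2)$, or $M$ is orientable and $[\Sigma]\neq0$ in $H_m(M;\ZZ)$.
\item $N=\Sp^2$ and $\Sigma$ is not null-homotopic. This follows from the Hurewicz theorem in the universal cover.
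\item $N=\RP^m$ with $m$ even, since $N$ is then not the boundary of any compact manifold.
\end{itemize}
The first case includes every non-separating neck with $k=1$.

Let $\nu_{z,t;s}$ be the conjugate heat kernel measure at time $s$ based at $(z,t)$, and let $d_t$ be the distance at time $t$.

\begin{Thm}\label{t:main}
For each small $\eps>0$, there is $\delta>0$ with the following property. Let $(M,g_t)$, $t\in[0,T)$, be a flow, and let $(p,0)$ be the center of an essential $\delta$-neck with $\ell(p,0)=1$. Set $U=B_0(p,1/\eps)$. Then $T\leq1+\eps$, and every point of $U\times[0,T)$ is the center of an $\eps$-neck and satisfies
\begin{align}
(T-t)\,S&\leq(1+\eps)\,\frac m2\,,\label{e:typeI}\\
\frac{\dist(\Rm,\cC)}{S}+\frac{|\nabla\Rm|}{S^{3/2}}&\leq\frac{C}{\left(\log(2+S)\right)^{1/3}}\,.\label{e:HI}
\end{align}
Furthermore, if $\int d_0(p,\cdot)\,d\nu_{z,t;0}\leq\frac1{2\eps}$, then $z\in U$.
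\end{Thm}

The constants do not depend on the geometry of $M$ outside the neck. The last claim says that nothing enters from outside: $U\times[0,T)$ contains a full parabolic neighborhood in the sense of Bamler, \cite{B1}. The bound \eqref{e:HI} is a local Hamilton--Ivey estimate in all dimensions, with an exponent that we have not tried to optimize.

The topological assumption cannot be dropped. The product of $\RR^{k-1}$ and the Bryant soliton has arbitrarily good necks, and each of them is eventually swallowed by the tip. For closed flows, this behavior occurs at degenerate neck pinches, \cite{GZ,AIK}.

Theorem \ref{t:main} follows from an alternative that holds for all necks. Here $\eps_0>0$ is a fixed small constant, chosen in Sections \ref{s:cap} and \ref{s:prop}.

\begin{Thm}\label{t:alt}
There is $r_0$ so that, given $\Lambda\geq2n$ and $\eps>0$, there is $\delta>0$ with the following property. Let $(M,g_t)$, $t\in[0,T)$, be a flow, and let $(p,0)$ be the center of a $\delta$-neck with $\ell(p,0)=1$ and cross-section $\Sigma$. Then at least one of the following holds:
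\begin{itemize}
\item[(A)] Each $(p,t)$ with $t<T$ is the center of an $\eps$-neck and satisfies \eqref{e:typeI} and \eqref{e:HI}, with $C=C(\Lambda)$. Moreover, $\eps$ can be replaced by any $\eps'>0$ once $S(p,t)\geq S_0(\eps',\Lambda)$.
\item[(B)] Some $(q,t)$ with $d_0(p,q)\leq r_0$ is the center of an $\eps_0$-neck whose cross-section is isotopic to $\Sigma$, and
\[
n\,\ell(q,t)\leq t<T-\Lambda\,\ell(q,t)\,.
\]
\end{itemize}
\end{Thm}

In case (B), the flow outlives one of its necks. Proposition \ref{p:cap} shows that such a neck is capped off: its cross-section bounds, and does so on the scale of the neck.

Suppose now that a closed flow has the tangent flow $\RR^k\times N$ at a singular point at time $T$. The convergence to the tangent flow is smooth, \cite{B2}. Hence there are centers $(p_i,t_i)$ of $\delta_i$-necks with $\delta_i\to0$, $t_i\to T$ and $\ell_i/(T-t_i)\to1$, where $\ell_i=\ell(p_i,t_i)$. The conjugate heat kernel of the singular point has mean distance $O(\sqrt{\ell_i})$ from $p_i$ at time $t_i$. For a fixed large $A$, the set
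\begin{equation}
P_i=\Big\{(z,t)\ :\ t_i\leq t<T\,,\ \int d_{t_i}(p_i,\cdot)\,d\nu_{z,t;t_i}\leq A\sqrt{\ell_i}\Big\}
\end{equation}
is therefore a parabolic neighborhood of the singular point.

\begin{Thm}\label{t:sing}
At a cylindrical singularity, at least one of the following holds:
\begin{enumerate}
\item For some $i$, every point of $P_i$ is the center of an $\eps_0$-neck, and $(T-t)\,S\leq\frac m2+o(1)$ on $P_i$ as $t\to T$. Every sequence in $P_i$ with $S\to\infty$ converges smoothly to $\RR^k\times N$ after rescaling by the curvature.
\item Along a subsequence, there are centers $(q_i,s_i)$ of $\eps_0$-necks with $s_i\geq t_i$ and $d_{t_i}(p_i,q_i)=O(\sqrt{\ell_i})$, so that $(T-s_i)\,S(q_i,s_i)\to\infty$ and the cross-sections bound.
\end{enumerate}
If the necks at $(p_i,t_i)$ are essential, then (1) holds.
\end{Thm}

In particular, a bubble sheet $\RR^{n-2}\times N^2$ can be of Type II only when $N$ is a null-homotopic sphere. We also get a rigidity theorem for ancient flows.

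\begin{Cor}\label{c:ancient}
Let $(M,g_t)$ be an ancient flow. Suppose that $(M,|t_i|^{-1}g_{t_i},p)$ converges smoothly to $(\RR^k\times N,\bar g_{-1})$ for some $p\in M$ and $t_i\to-\infty$. If these necks are essential, then the flow is the shrinking cylinder.
\end{Cor}

We do not classify the caps in case (2) of Theorem \ref{t:sing}. Thus the general canonical neighborhood problem for null-homotopic bubble sheets is not solved here.

\subsection{What goes into the proof?}
To first order, a neck is described by a solution $w$ of the heat equation on $\RR^k$. Its final value $w_0(x)$ predicts when the cross-section over $x$ becomes extinct. As the neck shrinks around $x=0$, the gradient of $w_0$ is unstable and the Hessian is neutral. Either one can destroy the neck. Three ingredients prevent this:
\begin{enumerate}
\item A flow cannot outlive an essential neck.
\item This crude bound improves itself to a sharp one.
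\item The mixed curvature is a supersolution to second order.
\end{enumerate}

\subsection{Heat coordinates and caps}
Cut off the Euclidean coordinates of a neck and evolve them by the heat equation on all of $M$. Heat kernels concentrate, whatever the curvature. Consequently, a level set of the evolving coordinates is a cobordism that starts at the cross-section. Since the neck has positive scalar curvature, this cobordism ends after a time comparable to $\ell$. If the flow is still smooth at that time, then the cross-section bounds.

\subsection{The lifespan of a neck}
Suppose that a neck differs from a cylinder by $E$. The error grows roughly like $\ell^{-1/2}$ as the neck shrinks, so the neck survives until $\ell$ has dropped by the factor $E$. Applying the crude bound at that moment gives
\[
T-t\leq(1+K\,E)\,\ell\,.
\]
This is precise enough to be seen by the linearization, and it holds at all nearby points. Hence either the flow stops before the neck has time to deteriorate, or $w_0$ has a minimum at the center. At a minimum the gradient vanishes and the Hessian is nonnegative.

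\subsection{The mixed curvature}
It remains to see that a nonnegative Hessian decays. On a neck, the Ricci tensor singles out the directions along the cross-section. Let $\zeta$ be the sum of the sectional curvatures of the planes with one direction along the cross-section and one orthogonal to it, divided by $S$. The linear part of $(\partial_t-\Delta)\,\zeta$ vanishes identically. Up to terms that decay on small scales,
\[
\zeta\approx-\Delta w\qquad\text{and}\qquad\ell\,(\partial_t-\Delta)\,\zeta\geq|\Hess_w|^2\,.
\]
This gives a Riccati inequality for the heat kernel average of $\zeta$.

All of the quantities that we iterate are curvature invariants. Coordinates adapted to the size of the error are used once, on a compact set and at a single time.

\subsection{Relation to earlier work}
Rigidity of cylinders among shrinkers is due to Colding--Minicozzi, \cite{CM1}, and independently to Li--Wang, \cite{LW}, when $k=1$. It was extended to other cross-sections by Li--Zhang, \cite{LZ}, and Fang--Li, \cite{FL2}. Strong uniqueness of cylindrical tangent flows was proven by Fang--Li, \cite{FL1}, and Li, \cite{Li}. Our inequality for $\zeta$ plays the role of the quadratic rigidity of \cite{CM1}. The use of pseudolocality to gain room at each step goes back to \cite{CIM,CM1}.

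The closest work is that of Bamler--Lai, \cite{BL2}. They show that an ancient flow asymptotic to a cylinder is the cylinder or is governed by a linear or a quadratic mode. In the linear case it is exponentially asymptotic to the Bryant soliton times a Euclidean factor. They also propagate necks across a time interval when there is a neck at \emph{both} ends of the interval. Theorems \ref{t:main} and \ref{t:alt} assume a neck only at the initial time. Our proofs do not use \cite{BL2} or the rigidity theorems above. For steady solitons with $k=1$, see Chan--Lai, \cite{CL}. In mean curvature flow, where there is an avoidance principle, canonical neighborhoods of cylindrical singularities are known by \cite{CHH,BL1}.

Moving the base point to exclude unstable modes is an idea of Merle--Zaag, \cite{MZ}, for the semilinear heat equation. There the contradiction comes from an elementary blowup criterion, and Proposition \ref{p:cap} takes its place here. In dimension three, topology bounds the lifespan through minimal spheres and width, \cite{H2,P2,CM2}. Degree arguments for almost splitting maps are familiar from Ricci curvature, \cite{C}.

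\section{Necks that are outlived}\label{s:cap}

The result of this section is the only place where topology enters.

\begin{Pro}\label{p:cap}
The following holds if $\eps_0$ is small. Let $(p,t_0)$ be the center of an $\eps_0$-neck, and suppose that the flow is defined on $[t_0-n\,\ell,\,t_0+2n\,\ell]$, where $\ell=\ell(p,t_0)$. Then the neck is not essential.

More precisely, a slice of the neck bounds a compact submanifold $W\subset M\times[t_0,t_0+n\,\ell]$ with trivial normal bundle, and each $(z,t)\in W$ has $\int d_{t_0}(p,\cdot)\,d\nu_{z,t;t_0}\leq C\sqrt\ell$.
\end{Pro}

Write $\Box=\partial_t-\Delta$. For a conjugate heat kernel $\nu_s=\nu_{z,t;s}$, we have $\frac{d}{ds}\int u\,d\nu_s=\int\Box u\,d\nu_s$. If $\Box u=0$, then $\Box|\nabla u|^2=-2\,|\Hess_u|^2$, so the heat equation preserves Lipschitz bounds. In particular, $\Box\,\e^{\lambda u}\geq-\lambda^2\,\e^{\lambda u}$ when $u$ starts out $1$-Lipschitz. This gives the concentration inequality of Hein--Naber, \cite{HN}; cf.\ \cite{B1}. If $u$ is $1$-Lipschitz at time $s$, $\bar u=\int u\,d\nu_s$ and $\lambda\in\RR$, then
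\begin{equation}\label{e:conc}
\int\e^{\lambda\,(u-\bar u)}\,d\nu_s\leq\e^{\lambda^2(t-s)}\qquad\text{and}\qquad\int|u-\bar u|\,d\nu_s\leq C\sqrt{t-s}\,.
\end{equation}
The inequality $\Box S\geq\frac2n\,S^2$ has two standard consequences. On a flow that starts at time $t_*$,
\begin{equation}\label{e:scal}
S(\cdot,t)\geq-\frac{n}{2\,(t-t_*)}\qquad\text{and}\qquad\int S\,d\nu_{z,t;s}\leq\frac{n}{2\,(t-s)}\,.
\end{equation}
The second holds because $\int S\,d\nu_s$ is a finite supersolution of $y'=\frac2n\,y^2$ up to time $t$.

\begin{proof}[Proof of Proposition \ref{p:cap}]
The hypotheses hold in every covering to which the neck lifts, so it is enough to construct $W$. We may take $t_0=0$ and $\ell=1$. Then $S\geq-\frac12$ on $M$ at time $0$.

Let $x$ be the Euclidean coordinate on the neck and set $r=1/(4\,\eps_0)$. Fix a smooth cutoff $\phi$ that is one on $[0,2]$ and zero on $[3,\infty)$. On the neck, define
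\[
b=\min\{|x|,3r\}\qquad\text{and}\qquad X=\phi(|x|/r)\,x\,.
\]
Extend these to $M$ by $3r$ and $0$. Their Lipschitz constants are bounded independently of $r$. Use the same letters for the solutions of the heat equation on $M\times[0,2n]$ with these initial values. By \eqref{e:conc}, for each $(z,t)$,
\begin{equation}\label{e:bX}
\int\big|(b,X)(\cdot,0)-(b,X)(z,t)\big|\,d\nu_{z,t;0}\leq C\,.
\end{equation}
When $r$ is large, this has two consequences.

Suppose first that $b(z,t)=r$. By \eqref{e:bX}, the initial values at some point are within $C$ of $(b,X)(z,t)$. At that point $r-C\leq|x|\leq r+C$, so $X=x$ there. Hence $|X(z,t)|\geq r-2C>1$.

Suppose next that $b(z,t)\leq r$. Then $\nu_{z,t;0}$ gives mass at most $C/r$ to the complement of $\{|x|\leq2r\}$. On the neck, $S\geq\frac m2-C\eps_0\geq\frac34$. Thus $\int S\,d\nu_{z,t;0}\geq\frac12$, and \eqref{e:scal} gives $t\leq n$.

The function $3r-b$ has compact support initially, so it tends to zero at spatial infinity uniformly in time. Therefore $\{b\leq r\}$ is compact. Choose a regular value $y$ of $X:M\times(0,2n)\to\RR^k$ with $|y|<1$, and set
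\[
W=\{X=y\}\cap\{b\leq r\}\,.
\]
This set misses $\{b=r\}$ and $\{t>n\}$. At time $0$, $X=x$ is a submersion on $\{b\leq r\}$. So $W$ is a compact submanifold whose boundary is $\{x=y\}\times\{0\}$, and $dX$ trivializes its normal bundle.

Finally, if $(z,t)\in W$, then \eqref{e:bX} puts half of the mass of $\nu_{z,t;0}$ in $\{|x|\leq C\}$. Applying \eqref{e:conc} to $d_0(p,\cdot)$ gives the last claim.
\end{proof}

\section{Propagation of necks}\label{s:prop}

This section shows that the distance to a cylinder grows by at most a fixed factor while a neck shrinks by a fixed factor. If $(q,t)$ is the center of an $\eps_0$-neck, set
\[
D(q,t)=\min\big\{1\,,\ \ell\,\dist(\Rm,\cC)+\ell^{3/2}\,|\nabla\Rm|\big\}\,.
\]
Otherwise, set $D(q,t)=1$. When $S(p,t)>0$, define the scale-invariant error
\begin{equation}
\cE(p,t)=\sup_{q\in M}\ D(q,t)\,\exp\Big(-\frac{d_t(p,q)}{\sqrt{\ell(p,t)}}\Big)\,.
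\end{equation}
At the center of a $\delta$-neck, $\cE$ tends to zero with $\delta$.

\begin{Pro}\label{p:prop}
There are $\eps_1>0$ and $C$ so that the following holds. Suppose that the flow is defined on $[-1,T)$, $\ell(p,-1)=1$, and $\cE(p,-1)\leq E$, where $0<E\leq\eps_1$. Let $\Omega=B_{-1}(p,\log(1/E)-C)$, and let $t<T$.
\begin{enumerate}
\item If $t\in[-1,-\frac15]$, then $g_t$ has uniformly bounded geometry on $\Omega$, and there
\[
\dist(\Rm,\cC_\tau)+|\nabla\Rm|\leq C\,E\,\e^{d_{-1}(p,\cdot)}\,.
\]
\item If $t\in[-\frac35,-\frac15]$, then each point of $\Omega$ is the center of an $\eps_0$-neck. The cross-sections of all $\eps_0$-necks centered at these points, or at $(p,-1)$, are isotopic.
\item If $t\in[-\frac35,-\frac15]$, then every $q\in M$ satisfies
\begin{align}
\min\{d_{-1}(p,q),\log(1/E)\}&\leq1.1\,d_t(p,q)+C\,,\label{e:dist}\\
D(q,t)&\leq C\,E\,\e^{1.1\,d_t(p,q)}\,.\label{e:tail}
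\end{align}
\end{enumerate}
\end{Pro}

We will use the following standard fact.
\begin{itemize}
\item[(P)] Suppose that flows are defined on $[-1,T_\alpha)$ and their pointed initial slices converge in $C^5$ to a complete quotient $X$ of the cylinder $\RR^k\times\Sp^m$ at time $-1$. Then, on compact subsets of $X\times[-1,0)$ and for $t<T_\alpha$, a subsequence converges in $C^3$ to the shrinking quotient. The convergence is smooth for $t>-1$. It is smooth up to $t=-1$ if the initial convergence is smooth.
\end{itemize}
Indeed, pseudolocality, \cite{P1,CTY,Lu}, and Shi's estimates, \cite{S}, give uniform bounds for a definite time on larger and larger balls. The limit is complete with bounded curvature, so it is the shrinking quotient by \cite{CZ}. The argument can then be repeated.

Let $D_t$ be the time derivative in evolving orthonormal frames. Regard $\Rm$ as an operator on $\mathfrak{so}(n)$, normalized to be the identity on the unit sphere. By \cite{H1},
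\begin{equation}\label{e:Rm}
(D_t-\Delta)\Rm=Q(\Rm)\,,\qquad Q(\Rm)=2\,(\Rm^2+\Rm^{\#})\,.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:prop}]
We have $|\nabla\sqrt\ell|\leq C\,D$ wherever $D<1$. Integrate this along geodesics from $p$. On the set where $E\,\e^{d_{-1}(p,\cdot)}$ is small, we get
\begin{equation}\label{e:init}
\dist(\Rm,\cC_1)+|\nabla\Rm|\leq C\,E\,\e^{d_{-1}(p,\cdot)}\qquad\text{at time }-1\,.
\end{equation}

\noindent\textbf{Step 1: Qualitative control.}
Consider a sequence of flows and points $q$ with $E\,\e^{d_{-1}(p,q)}\to0$. Larger and larger balls around $q$ consist of centers of $\eps_0$-necks. By \eqref{e:init}, a subsequence of the initial slices converges in $C^5$ to a locally symmetric space $X$, which is a quotient of $\RR^k\times\Sp^m$.

Around each of its points, $X$ is $2\eps_0$-close to $B^k_{0.95/\eps_0}\times N$. Nearby homomorphisms from a finite group to a Lie group are conjugate. So, if $\eps_0$ is small, $X$ is a bundle over a flat manifold with fibers isometric to $N$. A geodesic loop in the base of length less than $1.8/\eps_0$ would lift to a loop in one neck. It would then have finite order, which is impossible in a flat manifold. Thus
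\begin{equation}\label{e:embed}
\text{each point of $X$ is the center of an isometric copy of }B^k_{0.9/\eps_0}\times N\,.
\end{equation}

By (P), the flow near each point of $\Omega$ is as close as we like to such a shrinking quotient, on as large a ball as we like, once the constant in the definition of $\Omega$ is large. This gives bounded geometry. Since $0.9/\sqrt{3/5}>1$, \eqref{e:embed} gives the necks in (2). The cross-section of an $\eps_0$-neck is $C^1$-close to a fiber of $X$, and hence isotopic to it. As $\Omega$ is connected, (2) follows.

On $X$, we have $d_{-1}\leq d_t+C$. Follow a minimizing $g_t$-geodesic from $p$ until it reaches $q$ or leaves $\Omega$, and cut it into pieces of a fixed large length. The $g_{-1}$-distance between the ends of a full piece is at most $1.1$ times its length. Adding up gives \eqref{e:dist}.

\noindent\textbf{Step 2: Linear control.}
On $\Omega$, the tensor $\tau\Rm$ lies in a region where $\dist^2(\cdot,\cC_1)$ is smooth. The vector field $Q(R)-R$ vanishes for $R\in\cC_1$. Therefore \eqref{e:Rm} and the equation for $\nabla\Rm$ show that
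\[
\Psi=\dist^2(\tau\Rm,\cC_1)+|\nabla\Rm|^2\qquad\text{satisfies}\qquad\Box\Psi\leq C\,\Psi\,.
\]
Choose a smooth function $\tilde d$ on $\Omega$ with $|\tilde d-d_{-1}(p,\cdot)|\leq1$ and with bounded gradient and Hessian. These bounds persist in time because $\Rm$ and $\nabla\Rm$ are bounded. For $C'$ large, $C'E^2\exp(2\tilde d+C'(t+1))$ is a supersolution. It is at least $\Psi$ initially, by \eqref{e:init}. It is at least $\Psi$ on $\partial\Omega$, where $E\,\e^{\tilde d}$ is bounded below. The maximum principle gives (1).

For $q\in\Omega$, \eqref{e:tail} follows from (1), (2) and \eqref{e:dist}. For $q\notin\Omega$, it follows from \eqref{e:dist} and $D\leq1$.
\end{proof}

\subsection{The sequence of scales}
Starting from $(p,t_0)$, define
\begin{equation}
\ell_j=\ell(p,t_j)\,,\qquad\cE_j=\cE(p,t_j)\,,\qquad t_{j+1}=t_j+\tfrac12\,\ell_j\,.
\end{equation}
If $\cE_j\leq\eps_1$ and $t_{j+1}<T$, then Proposition \ref{p:prop} gives
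\begin{equation}\label{e:step}
\cE_{j+1}\leq C\,\cE_j\qquad\text{and}\qquad|\ell_{j+1}-\tfrac12\,\ell_j|\leq C\,\cE_j\,\ell_j\,.
\end{equation}
Decrease $\eps_1$ so that $0.49\leq\ell_{j+1}/\ell_j\leq0.51$. Then $\cE(p,t)\leq C\,\cE_j$ for all $t<T$ in $[t_{j+1},t_{j+2}]$.

\begin{Lem}\label{l:track}
After decreasing $\eps_1$, the following holds. Suppose that $t_J<T$ and $\cE_j\leq\eps_1$ for all $j\leq J$.
\begin{enumerate}
\item If $j\leq J$ and $d_{t_j}(p,q)\leq2\sqrt{\ell_j}$, then $d_{t_0}(p,q)\leq r_0\sqrt{\ell_0}$ for a constant $r_0$.
\item If $t\in[t_J,t_{J+1}]$, $t<T$, $j\leq J$, $s\in[t_j,t_{j+1}]$ and $s\leq t$, then for each $\lambda>0$
\[
\int\exp\Big(\lambda\,\frac{d_s(p,\cdot)}{\sqrt{\ell_j}}\Big)\,d\nu_{p,t;s}\leq C_\lambda\,.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
Set $y_i=d_{t_i}(p,q)/\sqrt{\ell_i}$. By \eqref{e:dist}, $\min\{y_i,\log(1/\eps_1)\}\leq0.8\,y_{i+1}+C$. Backward induction gives (1) with $r_0=2+5C$, provided that $\log(1/\eps_1)>r_0$.

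For (2), set $\mu(s,t)=\int d_s(p,\cdot)\,d\nu_{p,t;s}$. The heat solution that starts from $d_s(p,\cdot)$ is $1$-Lipschitz at a later time $s'$, and its value at $p$ is $\mu(s,s')$. Hence
\[
\mu(s,t)\leq\mu(s,s')+\mu(s',t)\,.
\]
Suppose that $s$ and $s'$ both lie in $[t_i,t_{i+1}]$. The geometry near $p$ is bounded on the scale $\sqrt{\ell_i}$, so $\nu_{p,s';s}$ gives a definite mass to $B_s(p,\sqrt{\ell_i})$. By \eqref{e:conc}, $\mu(s,s')\leq C\sqrt{\ell_i}$. Summing a geometric series gives $\mu(s,t)\leq C\sqrt{\ell_j}$. Since $t-s\leq2\,\ell_j$, \eqref{e:conc} gives (2).
\end{proof}

\section{The mixed curvature}

The result of this section is Proposition \ref{p:zeta}, which will control the neutral modes. Near $\cC$, the $m$ largest eigenvalues of $\Ric$ are separated from the others. Let $\pi$ be the projection onto the sum of their eigenspaces. We use \emph{fiber} indices $a,b,c$ for the image of $\pi$ and \emph{base} indices $i,j$ for its kernel. Define
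\begin{equation}
\zeta=\frac1S\,\sum_{i,a}\Rm_{iaia}\,.
\end{equation}
This is a smooth $O(n)$-invariant function of the curvature tensor near $\cC$. It is homogeneous of degree zero and vanishes on $\cC$. On a flow, we set $\zeta=0$ at points that are not centers of $\eps_0$-necks. Then $|\zeta|\leq C\,D$ everywhere.

On the set of centers of $\eps_0$-necks, \eqref{e:Rm} and the chain rule give
\begin{equation}\label{e:boxzeta}
\Box\zeta=F(\Rm)-\sum_{l=1}^n d^2\zeta\,(\nabla_l\Rm,\nabla_l\Rm)\,,\qquad F=d\zeta(Q)\,.
\end{equation}

\begin{Pro}\label{p:zeta}
The functions $F$ and $\zeta$ have the following properties.
\begin{enumerate}
\item $F$ and $dF$ vanish on $\cC$. Thus $\ell\,|\Box\zeta|\leq C\,D^2$ at centers of $\eps_0$-necks.
\item Suppose that $\Rm$ is diagonal with sectional curvatures $K_{ab}=\kappa$, $K_{ia}=k_i$ and $K_{ij}=0$, where $|k_i|\ll\kappa$. Then
\[
F=\frac{2m}{S}\,\sum_ik_i^2+O\big(\max_i|k_i|^3/\kappa^2\big)\,.
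\]
\item $d^2\zeta\leq0$ on the tangent spaces of $\cC$.
\end{enumerate}
\end{Pro}

We first linearize $Q$. A tensor in $\cC_\tau$ has the form $\kappa\,\Pi$, where $\Pi$ is the projection onto $\mathfrak{so}(m)$ and
\[
(m-1)\,\kappa=\frac1{2\tau}\,.
\]
Let $b_\gamma$ be an orthonormal basis of $\mathfrak{so}(m)$, and let $\Cas=-\sum b_\gamma^2$ be its Casimir operator on tensors. This is $m-1$ on fiber vectors, and it is at least $m-1$ on every nontrivial irreducible tensor representation of $SO(m)$. It is $2m$ on trace-free symmetric two-tensors and $4(m-1)$ on Weyl tensors.

\begin{Lem}\label{l:Q}
If a curvature tensor $Z$ has exactly $f$ fiber indices, then
\[
dQ_{\kappa\Pi}(Z)=\frac{f}{2\tau}\,Z-\kappa\,\Cas Z\,.
\]
\end{Lem}

\begin{proof}
By the definition of $\#$, see \cite{BW}, we have $2\,\Pi\#Z=-\sum\ad_{b_\gamma}Z\ad_{b_\gamma}$. Set $G=-\sum\ad_{b_\gamma}^2$. Then $\Cas Z=GZ+ZG+2\sum\ad_{b_\gamma}Z\ad_{b_\gamma}$, and so
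\[
\kappa^{-1}\,dQ(Z)=2\,(\Pi Z+Z\Pi+2\,\Pi\#Z)=(2\Pi+G)\,Z+Z\,(2\Pi+G)-\Cas Z\,.
\]
On two-forms with two, one and no fiber indices, $G$ is $2(m-2)$, $m-1$ and $0$. Thus $2\Pi+G$ is $m-1$ times the number of fiber indices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:zeta}]
The variation of $\pi$ is off-diagonal, so it does not contribute to $d\zeta$ at a point of $\cC$. Therefore
\begin{equation}\label{e:dzeta}
d\zeta(Z)=\frac1S\sum_{i,a}Z_{iaia}\qquad\text{on }\cC\,.
\end{equation}
The function $F$ is the derivative of $\zeta$ along the ODE $\Rm'=Q(\Rm)$. This ODE preserves $\cC$, so $F=0$ there. The sum in \eqref{e:dzeta} sees only the part of $Z$ with $f=2$ and $\Cas=0$. By Lemma \ref{l:Q}, this part grows at the rate $1/\tau$ under the linearized ODE, and so does $S$. Hence $d\zeta(Z)$ is constant, and $dF=0$ on $\cC$. This gives (1).

For (2), diagonal tensors remain diagonal under the ODE, and
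\[
K_{pq}'=2\,\Big(K_{pq}^2+\sum_{l\neq p,q}K_{pl}\,K_{ql}\Big)\,.
\]
Set $\rho=(m-1)\,\kappa$ and $\sigma=\sum k_i$. Then $\sum K_{ia}=m\,\sigma$, and its derivative is $2m\sum k_i^2+2\rho\,m\,\sigma$. Also,
\[
S=m\,(\rho+2\sigma)\qquad\text{and}\qquad S'=2\,|\Ric|^2=2m\,(\rho+\sigma)^2+2m^2\sum k_i^2\,.
\]
Thus $S'/S=2\rho+O(\max|k_i|^2/\kappa)$, and (2) follows from the quotient rule.

For (3), let $R(s)$ be a curve in $\cC$, with projections $\pi(s)$, and set $V_{ia}=\pi_{ia}'(0)$. In the frame at $s=0$, we have $\pi_{ii}(s)=s^2\sum_aV_{ia}^2+O(s^3)$. Therefore
\[
\sum_{i,a}R(s)_{iaia}=\kappa(s)\sum_{i,a}\big(\pi_{ii}\,\pi_{aa}-\pi_{ia}^2\big)=(m-1)\,\kappa\,|V|^2\,s^2+O(s^3)\,.
\]
So $d\zeta(R'')\geq0$ by \eqref{e:dzeta}. Since $\zeta(R(s))=0$, we get $d^2\zeta(R',R')=-d\zeta(R'')\leq0$.
\end{proof}

\section{Linearizing the curvature}

The main result of this section describes a very good neck, on small scales, by a single solution of the heat equation.

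Consider a sequence of flows on $[-1,T_\alpha)$ with $T_\alpha>-\frac12$, and points $p_\alpha$ with
\begin{equation}\label{e:seq}
\ell(p_\alpha,-1)=1\qquad\text{and}\qquad\cE(p_\alpha,-1)\leq E\,,\qquad0<E=E_\alpha\to0\,.
\end{equation}
By (P), a subsequence converges to a shrinking quotient $X$. We lift everything to $\RR^k\times\Sp^m$, with the base point over $x=0$. In this section, $\mathcal O(s)$ denotes a quantity bounded by $C\,s\,\e^{|x|}$, where $C$ does not depend on the sequence.

\begin{Thm}\label{t:lin}
There is $\beta\in(0,\frac12]$ so that the following holds for a subsequence. There is a solution $w$ of the heat equation on $\RR^k\times[-\frac12,0]$ whose spatial derivatives of order at most four are $\mathcal O(1)$. Set $w_0=w(\cdot,0)$. Uniformly on compact subsets of $\{-\frac12\leq t<0\}$, and for $t<T_\alpha$,
\begin{align}
t+\ell&=E\,\big(w_0+\mathcal O(\tau)\big)+o(E)\,,\label{e:life}\\
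D&\leq C\,E\,\big(\tau^{-\frac12}\,|\nabla w|+|\Hess_w|+\mathcal O(\tau^\beta)\big)+o(E)\,,\label{e:Dlin}\\
\zeta&=-E\,\big(\Delta w+\mathcal O(\tau^\beta)\big)+o(E)\,,\label{e:zlin}\\
\tau\,\Box\zeta&\geq E^2\,\Big(|\Hess_w|^2-C\,\tau^\beta\,\e^{|x|}\,\big(\e^{|x|}+\tau^{-\frac12}\,|\nabla w|\big)\Big)+o(E^2)\,.\label{e:zquad}
\end{align}
\end{Thm}

Let $\Pi$ be the projection onto the two-forms on the image of $\pi$, and let $\kappa=\kappa(\tau)$ be as above. Applying Proposition \ref{p:prop} repeatedly shows that $\Rm-\kappa\,\Pi$ and $\nabla\Rm$ are $O(E)$ on compact sets. The tensor $\nabla\Rm$ solves a linear parabolic system. So, for $t>-1$, all derivatives of these two tensors are $O(E)$, as are $\nabla\pi$ and its derivatives. Passing to a subsequence gives smooth limits
\begin{equation}
Z=\lim E^{-1}\,(\Rm-\kappa\,\Pi)\qquad\text{and}\qquad Y=\lim E^{-1}\,\nabla\Rm\,.
\end{equation}
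They are $\mathcal O(1)$ for $t\leq-\frac12$, and they grow at most exponentially in $x$ on every compact time interval.

The next lemma shows that $Z$ and $Y$ come from a variation of the metric; cf.\ \cite{MR}. Let $\mathbf Z$ and $\mathbf Y$ be the linearizations at the cylinder of the operators $g\mapsto\Rm-\kappa\,\Pi$ and $g\mapsto\nabla\Rm$.

\begin{Lem}\label{l:chart}
For each fixed time $t>-1$ and each ball $B\subset\RR^k$, there is a symmetric two-tensor $h$ on $B\times\Sp^m$ with $Z=\mathbf Z(h)$ and $Y=\mathbf Y(h)$.
\end{Lem}

\begin{proof}
Pull the metrics back to $B'\times\Sp^m$, where $B'$ is a larger ball. All of the estimates below hold with any fixed number of derivatives. Give $\ker\pi$ the projected Levi-Civita connection, and give $\operatorname{im}\pi\oplus\RR$ the metric connection
\[
\tilde\nabla_\xi(V,s)=\big(\pi\nabla_\xi V+\sqrt\kappa\,s\,\pi\xi\,,\ \xi s-\sqrt\kappa\,\langle\xi,V\rangle\big)\,.
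\]
Both connections are flat on the cylinder. Their curvatures are sums of terms containing $\Rm-\kappa\,\Pi$ or $\nabla\pi$, so they are $O(E)$.

Cover $\Sp^m$ by two caps. Their intersection is connected because $m\geq2$. Over the product of $B'$ with each cap, a radial gauge has connection form $O(E)$. The transition function then has derivative $O(E)$, so it is $O(E)$-close to a constant. After a constant rotation, we can patch the two gauges. This gives orthogonal trivializations
\[
\ker\pi\cong\RR^k\qquad\text{and}\qquad\operatorname{im}\pi\oplus\RR\cong\RR^{m+1}
\]
with connection forms $O(E)$.

In these trivializations, the section $\theta=(0,\kappa^{-1/2})$ is a map to the sphere of curvature $\kappa$, and $d\theta=\pi+O(E)$. The $\RR^k$-valued one-form $1-\pi$ has exterior derivative $O(E)$. The Poincar\'e lemma on the same two sets gives a map $u$ to $\RR^k$ with $du=1-\pi+O(E)$. Hence $(u,\theta)$ pulls the cylinder metric back to $g_t+O(E)$.

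Normalize $u$ at one point. A subsequence of the maps $(u,\theta)$ converges to a local isometry of $B'\times\Sp^m$ into the cylinder, which is the restriction of a global isometry. Compose with its inverse. We obtain embeddings that converge to the inclusion and carry $g_t$ to $\bar g_t+E\,h_\alpha$, with $h_\alpha$ bounded. Let $h$ be a subsequential limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lin}]
\noindent\textbf{Step 1: The equations.}
Decompose $Z$ and $Y$ by the number $f$ of fiber indices and by the type of the $SO(m)$ representation. For $Y$, the derivative index is counted too. This decomposition is parallel on the cylinder. We claim that a component $A$ with Casimir eigenvalue $c$ satisfies
\begin{equation}\label{e:comp}
(D_t-\Delta)\,A=\frac\mu\tau\,A\,,\qquad\mu=\frac f2-\frac{c}{2\,(m-1)}\,,
\end{equation}
with one exception.

For $Z$, use \eqref{e:Rm} and Lemma \ref{l:Q}. The tensor $(D_t-\Delta)(\kappa\,\Pi)$ is the sum of $Q(\kappa\,\Pi)$, a term tangent to the orbit $\cC_\tau$, and a term of size $|\nabla\pi|^2=O(E^2)$. The tangent space of the orbit is the trace part of the components $Z_{iabc}$, and this part is the exception. Since $\Ric$ is block diagonal,
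\[
\sum_bZ_{ibab}=-\sum_jZ_{ijaj}\,.
\]
So the exceptional part is determined by the part with $f=1$, and it needs no separate estimate.

For $Y$, differentiate \eqref{e:Rm}. Commuting $\nabla$ with $D_t-\Delta$ adds a term that, on the cylinder, equals $2\kappa\sum(b_\gamma\otimes b_\gamma)\,Y$. Here the first factor acts on the derivative index and the second on the other four. This is the cross term of $-\kappa\Cas$ on five indices. The Casimir operator of the derivative index contributes $-\kappa\,(m-1)=-\frac1{2\tau}$ when that index is a fiber index, and this cancels its contribution to $\frac f{2\tau}$. Together with Lemma \ref{l:Q}, this gives \eqref{e:comp}.

\noindent\textbf{Step 2: The part that is not rotationally symmetric decays.}
Suppose that $A$ satisfies \eqref{e:comp} and that, on each sphere, it lies in the sum of the eigenspaces of the rough Laplacian with eigenvalue at least $\lambda/\tau$. The normalized $L^2$ norm of $A$ over the spheres is then a subsolution of $\partial_t-\Delta_{\RR^k}-(\mu-\lambda)/\tau$. Comparison on $\RR^k$, followed by interior estimates on the scale $\sqrt\tau$, gives
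\begin{equation}\label{e:decay}
|A|+\sqrt\tau\,|\nabla A|=\mathcal O(\tau^{\lambda-\mu})\,.
\end{equation}

Let $\bar Z$ and $\bar Y$ be the averages of $Z$ and $Y$ over $SO(m+1)$. We claim that, for some $\beta\in(0,\frac12]$,
\begin{equation}\label{e:rest}
\tau\,|Z-\bar Z|+\tau^{\frac32}\,|Y-\bar Y|=\mathcal O(\tau^\beta)\,.
\end{equation}
On a nontrivial $SO(m)$ type, $c\geq m-1$. Moreover $\lambda>0$, since the sphere has holonomy $SO(m)$ and there are no parallel sections. On the trivial type, the components of $Z-\bar Z$ and $Y-\bar Y$ are functions with mean zero, so $\lambda\geq\frac{m}{2(m-1)}>\frac12$. In both cases
\[
\mu-\lambda<\frac{f-1}{2}\,.
\]
This gives \eqref{e:rest} for the parts of $Z$ with $f\leq3$ and the parts of $Y$ with $f\leq4$.

Consider the part of $Z$ with $f=4$. Its trace-free Ricci and Weyl parts have $c>2(m-1)$, so $\mu<1$. Its scalar part has $\mu=2$, and spherical harmonics of degree at least two have $\lambda\geq\frac{m+1}{m-1}>1$. It remains to exclude degree one. By Lemma \ref{l:chart} and the Gauss equation, the scalar part is the linearized scalar curvature of the slice $\{x\}\times\Sp^m$ in the direction $h$. Its integral against a first harmonic $\phi$ is
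\[
\int_{\Sp^m}\big\langle\Hess_\phi-(\Delta\phi)\,g-\phi\,\Ric\,,\,h\big\rangle=0\,,
\]
since $\Hess_\phi=-\kappa\,\phi\,g$. This is the linearized Kazdan--Warner identity, \cite{KW}.

Finally, the part of $Y$ with $f=5$ is the derivative along the spheres of the part of $Z$ with $f=4$. So it is covered by \eqref{e:decay}. This proves \eqref{e:rest}.

\noindent\textbf{Step 3: The rotationally symmetric part.}
The operators $\mathbf Z$ and $\mathbf Y$ commute with rotations. Hence $\bar Z$ and $\bar Y$ come from the average of $h$. An invariant symmetric two-tensor has the form $h_B(x)+w(x)\,g_N$, where $h_B$ is a tensor on $\RR^k$. Thus $\bar Z$ and $\bar Y$ are the first order terms for a warped product
\[
(g_{\RR^k}+E\,h_B)+(\tau+E\,w)\,g_N\,.
\]
By the curvature formulas for warped products, $\bar Z$ has three parts:
\begin{equation}\label{e:warp}
-\frac{\kappa\,w}{\tau}\,\Pi\,,\qquad\bar Z_{iajb}=-\frac{w_{ij}}{2\tau}\,\delta_{ab}\,,\qquad\bar Z_{ijkl}\,.
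\end{equation}
The first has $\mu=2$. It determines $w$ on all of $\RR^k$ and shows that $w$ solves the heat equation. We have $w=\mathcal O(1)$ at time $-\frac34$. So $w$ extends up to time $0$ with the stated bounds. The last part has $\mu=0$, so \eqref{e:decay} lets us absorb it and its derivative in the error \eqref{e:rest}.

On the warped product, $|\nabla\pi|\leq C\,E\,|\nabla w|/\tau$. The derivative of the first part of \eqref{e:warp} and the derivative of $\kappa\,\Pi$ are both tangent to $\cC$. The derivative of the second part is $\mathcal O(\tau^{-1})$. Therefore, in each direction,
\begin{equation}\label{e:Ytan}
\tau^{\frac32}\,Y=\big(\text{a tangent vector to $\cC$ of length at most }C\,\tau^{-\frac12}\,|\nabla w|\big)+\mathcal O(\tau^\beta)\,.
\end{equation}

\noindent\textbf{Step 4: The expansions.}
Tracing \eqref{e:warp} gives
\[
S=\frac m{2\tau}-E\,\Big(\frac{m\,w}{2\tau^2}+\frac{m\,\Delta w}{\tau}+\mathcal O(\tau^{\beta-1})\Big)+o(E)\,.
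\]
Since $w=w_0+\mathcal O(\tau)$, this gives \eqref{e:life}. The first part of \eqref{e:warp} is tangent to $\cC$, so \eqref{e:Dlin} follows from \eqref{e:rest}, \eqref{e:warp} and \eqref{e:Ytan}. Equation \eqref{e:zlin} follows from \eqref{e:dzeta}.

For \eqref{e:zquad}, use \eqref{e:boxzeta}. By (1) in Proposition \ref{p:zeta}, $E^{-2}F(\Rm)$ converges to $\frac12\,d^2F(Z,Z)$, and tangent vectors to $\cC$ lie in the kernel of $d^2F$. Apply (2) with the $k_i$ equal to the eigenvalues of $-E\Hess_w/(2\tau)$. This gives
\[
\lim E^{-2}\,\tau\,F(\Rm)\geq|\Hess_w|^2-C\,\tau^\beta\,\e^{2|x|}\,.
\]
The gradient term in \eqref{e:boxzeta} is bounded below using \eqref{e:Ytan} and (3).
\end{proof}

Let $t_i$ be the sequence of times that starts at $(p_\alpha,-1)$. For fixed $i$, we have $t_i\to-2^{-i}$.

\begin{Cor}\label{c:norm}
Fix $i\geq1$ with $t_i<T_\alpha$, and set $\tau=2^{-i}$. If $q_\alpha$ converges to a point over $x$, then
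\[
\limsup\frac{\cE(q_\alpha,t_i)}{E}\leq C\,\Big(\tau^{-\frac12}\,|\nabla w_0(x)|+|\Hess_{w_0}(x)|+\tau^\beta\,\e^{|x|}\Big)\,.
\]
\end{Cor}

\begin{proof}
Apply \eqref{e:tail} at the previous step. It bounds $D(\cdot,t_i)/E$ by a multiple of $\exp(0.8\,d_{t_i}(p_\alpha,\cdot)/\sqrt\tau)$. The weight in $\cE(q_\alpha,t_i)$ decays faster than this grows. So the contribution to $\cE/E$ from outside a large ball is uniformly small, and we can use \eqref{e:Dlin} on the ball.

Set $y=|x'-x|/\sqrt\tau$. Taylor expansion around $(x,0)$ bounds the bracket in \eqref{e:Dlin} at $x'$ by
\[
\tau^{-\frac12}\,|\nabla w_0(x)|+(1+y)\,|\Hess_{w_0}(x)|+C\,\tau^\beta\,(1+y^2)\,\e^{|x|+\sqrt\tau\,y}\,.
\]
Multiply by $\e^{-y}$ and take the supremum.
\end{proof}

\section{The lifespan of a neck}

In this section, a crude bound for the lifespan is improved to a sharp one. Let the flow be defined on $[0,T)$. Fix $\Lambda\geq2n$, a set $V\subset M$ and a submanifold $\Sigma$. We assume:
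\begin{itemize}
\item[($\star$)] If $q\in V$, $n\,\ell(q,t)\leq t$, and $(q,t)$ is the center of an $\eps_0$-neck with cross-section isotopic to $\Sigma$, then $T-t\leq\Lambda\,\ell(q,t)$.
\end{itemize}
Call $(q,t)$ \emph{admissible} if $q\in V$, $\cE(q,t)\leq\eps_1$, and the cross-section at $(q,t)$ is isotopic to $\Sigma$. From here on, constants may depend on $\Lambda$.

\begin{Pro}\label{p:life}
There are $K$, $C$ and $\eps_2>0$ so that the following holds. Assume ($\star$). Let $(p,t_0)$ be admissible with $\cE_0\leq E$, where $0<E\leq\eps_2$.
\begin{enumerate}
\item $T-t_0\leq(1+K\,E)\,\ell_0$.
\item If $T-t_0<(1-K\,E)\,\ell_0$, then every $i$ with $t_i<T$ has $i\leq C\log(1/E)$ and $\cE_i\leq C\,E^{1/3}$.
\end{enumerate}
\end{Pro}

The proof uses the following bound for the growth of the error.

\begin{Lem}\label{l:growth}
There are an integer $L$ and $\eps>0$ so that if $\cE_0\leq\eps$ and $t_L<T$, then $\cE_L\leq2^{0.6\,L}\,\cE_0$.
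\end{Lem}

\begin{proof}
If $\cE_0=0$, then $\cE_L=0$ by \eqref{e:step}. For a sequence with $E=\cE_0\to0$, Corollary \ref{c:norm} gives $\limsup\cE_L/\cE_0\leq C\,2^{L/2}$ along a subsequence, with $C$ independent of $L$. Choose $L$ with $C\,2^{L/2}<2^{0.6\,L}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:life}]
Let $I_0$ be the least integer with $2^{-0.9\,I_0}\leq E$. Let $I$ be the last index $i\leq I_0$ with $t_i<T$. If $\eps_2$ is small, then Lemma \ref{l:growth} and \eqref{e:step} give inductively, for $i\leq I$,
\begin{equation}\label{e:grow}
\cE_i\leq C\,2^{0.6\,i}\,E\leq C\,E^{1/3}\qquad\text{and}\qquad\ell_i\leq2^{-0.9\,i}\,\ell_0\,.
\end{equation}
By Proposition \ref{p:prop}, each $(p,t_i)$ is admissible. By \eqref{e:step}, the predicted extinction times $T_i=t_i+\ell_i$ satisfy
\[
|T_{i+1}-T_i|\leq C\,\cE_i\,\ell_i\leq C\,2^{-0.3\,i}\,E\,\ell_0\,.
\]
Summing gives $|T_I-T_0|\leq C\,E\,\ell_0$.

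If $I<I_0$, then $T\leq t_{I+1}\leq T_I$. This gives (1), and \eqref{e:grow} gives (2).

If $I=I_0$, then $\ell_I\leq E\,\ell_0$ and $t_I\geq\ell_0/2\geq n\,\ell_I$. So ($\star$) gives $t_I<T\leq t_I+\Lambda\,\ell_I$. Therefore $|T-T_0|\leq K\,E\,\ell_0$ with $K=C+\Lambda$. This gives (1), and the hypothesis of (2) does not hold.
\end{proof}

\section{Necks improve}

The main result of this section is the following decay estimate. The theorems in the introduction will follow from it.

\begin{Thm}\label{t:decay}
There are $C$ and $\eps_3>0$ so that the following holds. Suppose that $\ell(p,0)=1$ and $\cE(p,0)\leq\eps_3$. Let $\Sigma$ be the cross-section at $(p,0)$, and assume ($\star$) with $V=\overline{B_0(p,r_0)}$. Start the sequence of scales at $(p,0)$. Then, for every $j$ with $t_j<T$,
\[
\cE_j\leq C\,\min\Big\{\cE_0\,,\ \frac1{j+1}\Big\}^{1/3}\,.
\]
\end{Thm}

We keep these hypotheses until the theorem is proven. Call $j$ \emph{tight} if
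\begin{equation}\label{e:tight}
T-t_j\geq(1-K\,\cE_j)\,\ell_j\,.
\end{equation}
Suppose that $t_J<T$, and that every $j\leq J$ is tight and has $\cE_j\leq\eps_1$. Set $\nu_s=\nu_{p,t_J;s}$ and
\begin{equation}
a_j=-\int\zeta\,d\nu_{t_j}\qquad\text{for }j\leq J\,.
\end{equation}
Lemma \ref{l:track} gives $|a_j|\leq C\,\cE_j$.

\subsection{A Riccati inequality}

\begin{Lem}\label{l:ric}
There are $C_0$ and $c_0>0$ so that, for each integer $L\geq1$, the following holds with $\theta=2^{-\beta L}$. If $j+2L\leq J$ and $\cE_j\leq\eps(L)$, then there is $A\geq0$ with
\begin{align}
\cE_{j+L}&\leq C_0\,(A+\theta)\,\cE_j\,,\label{e:r1}\\
|a_{j+i}-A\,\cE_j|&\leq C_0\,\theta\,\cE_j\qquad\text{for }i=L,\ L+1\,,\label{e:r2}\\
a_{j+L+1}-a_{j+L}&\leq-(c_0\,A^2-C_0\,\theta)\,\cE_j^2\,.\label{e:r3}
\end{align}
\end{Lem}

\begin{proof}
If $\cE_j=0$, take $A=0$. Otherwise, it is enough to prove the inequalities along a subsequence of any sequence with $E=\cE_j\to0$, with constants that depend neither on the sequence nor on $L$. Rescale and translate so that $t_j=-1$ and $\ell_j=1$. By tightness, $T\geq-K\,E$. So Theorem \ref{t:lin} applies at all times in $[-\frac12,0)$. Set
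\[
\sigma=2^{-L}\,,\qquad b=\nabla w_0(0)\,,\qquad H=\Hess_{w_0}(0)\,.
\]

\noindent\textbf{Step 1: The origin is almost a minimum of $w_0$.}
Let $|x|\leq1$, and choose points $q$ with $d_{-1}(p,q)\leq2$ that converge to a point over $x$. By Lemma \ref{l:track}, $q\in V$. By Proposition \ref{p:prop}, the point $(q,t_{j+i})$ is admissible for each fixed $i\geq1$, far out in the sequence. Apply (1) in Proposition \ref{p:life} there. With \eqref{e:life} and Corollary \ref{c:norm}, it gives
\[
\limsup\frac TE\leq w_0(x)+C\,2^{-i/2}\,.
\]
Letting $i\to\infty$, we get $\limsup T/E\leq\min_{|x|\leq1}w_0$.

On the other hand, $j+2L$ is tight. Using \eqref{e:life} and Corollary \ref{c:norm} with $\tau=\sigma^2$ gives
\[
\liminf\frac TE\geq w_0(0)-C\,(\sigma\,|b|+\sigma^2)\,.
\]
Therefore
\begin{equation}\label{e:min}
w_0(0)-\min_{|x|\leq1}w_0\leq C\,(\sigma\,|b|+\sigma^2)\,.
\end{equation}
The function $w_0$ is bounded in $C^4$ on the unit ball, so the left side is at least $|b|^2/C$. Thus $|b|\leq C\,\sigma$, and the left side is at most $C\,\sigma^2$. Second differences of $w_0$ with step $\sqrt\sigma$ now give $H\geq-C\,\sigma$. With $A=\max\{\operatorname{Tr}H,0\}$, we conclude that
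\begin{equation}\label{e:AH}
|b|\leq C\,\sigma\,,\qquad|A-\operatorname{Tr}H|\leq C\,\sigma\,,\qquad\frac{A}{\sqrt k}\leq|H|\leq C\,(A+\sigma)\,.
\end{equation}
Corollary \ref{c:norm} with $x=0$ and $\tau=\sigma$ gives \eqref{e:r1}.

\noindent\textbf{Step 2: Integrating against the heat kernel.}
Let $s\in[t_{j+L},t_{j+L+1}]$. In the limit, $\sigma/2\leq\tau\leq\sigma$. By Lemma \ref{l:track}, all exponential moments of $d_s(p,\cdot)/\sqrt\sigma$ with respect to $\nu_s$ are bounded independently of $L$.

Apply Proposition \ref{p:prop} at the index $j+L-1$. It gives
\[
D(\cdot,s)\leq C_L\,E\,\e^{C_L\,d_s(p,\cdot)}\qquad\text{on }M\,.
\]
It also shows that a ball of radius $c_L\log(1/E)$ around $p$ consists of centers of $\eps_0$-necks and has bounded geometry at these times. Let $\chi$ be a time-independent cutoff that is supported in this ball, is one on the ball of half the radius, and has bounded first and second derivatives. The $\nu_s$-measure of $\{\chi\neq1\}$ is $o(E^2)$. Differentiating $\int\chi\,\zeta\,d\nu_s$ gives
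\begin{equation}\label{e:da}
a_{j+L+1}-a_{j+L}=-\int_{t_{j+L}}^{t_{j+L+1}}\!\!\int\chi\,\Box\zeta\,d\nu_s\,ds+o(E^2)\,.
\end{equation}

We have $|\zeta|\leq C\,D$ and $\chi\,|\Box\zeta|\leq C_L\,D^2$. The moment bounds therefore make the integrals of $|\zeta|/E$ and $\chi\,|\Box\zeta|/E^2$ uniformly small outside a large fixed ball. Inside the ball, we use \eqref{e:zlin} and \eqref{e:zquad} at the lift closest to the base point. Taylor expansion and \eqref{e:AH} give
\[
|\Hess_w-H|+|\nabla w|\leq C\,(\sigma+|x|)\,\e^{|x|}\,.
\]
By the moment bounds, the error terms in \eqref{e:zlin} and \eqref{e:zquad}, and the errors from replacing $\Hess_w$ by $H$, all have $\nu_s$-integral at most $C\,\sigma^\beta=C\,\theta$. Here $C$ is independent of $L$. Hence
\[
\limsup\Big|\frac{a_{j+i}}E-\operatorname{Tr}H\Big|\leq C\,\theta\qquad\text{for }i=L,\ L+1\,,
\]
and, by \eqref{e:da},
\[
\limsup\frac{a_{j+L+1}-a_{j+L}}{E^2}\leq-(\log2)\,|H|^2+C\,\theta\,.
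\]
Together with \eqref{e:AH}, these give \eqref{e:r2} and \eqref{e:r3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:decay}]
If some $\cE_j$ vanishes, then so do all later ones. We can therefore restrict to indices with $\cE_j>0$.

We first choose the constants. We may assume that $C_0\geq1$, and we set $C_1=2\,C_0$. By \eqref{e:r1} and \eqref{e:r2}, there is $L_0$ so that
\begin{equation}\label{e:slave}
\cE_{j+L_0}\leq C_0\,a_{j+L_0}+\tfrac14\,\cE_j
\end{equation}
whenever Lemma \ref{l:ric} applies with $L_0$. Next, choose $L\geq L_0$ so that $\theta=2^{-\beta L}$ satisfies
\[
C_0\,C_1\,\theta\leq\frac14\qquad\text{and}\qquad C_0\,C_1^2\,\theta\leq\frac{c_0}{32}\,.
\]
Let $\eps_*=\min\{\eps_1,\eps_2,\eps(L_0),\eps(L)\}$, and set
\[
B_j=\Big(\frac1{C_2\,\cE_0}+\frac{c_0}{32}\,j\Big)^{-1}\,,
\]
where $C_2$ is a large constant depending on $L$. If $\eps_3$ is small, then $B_j\leq2\,B_{j+L+1}$ for all $j$.

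\noindent\textbf{Step 1: Tight indices.}
Suppose that $t_J<T$, and that every $j\leq J$ is tight and has $\cE_j\leq\eps_*$. We claim that
\begin{equation}\label{e:claim}
a_i\leq B_i\qquad\text{and}\qquad\cE_i\leq C_1\,B_i\qquad\text{for }i\leq J-L\,.
\end{equation}
For $i\leq L+1$, this follows from \eqref{e:step} and $|a_i|\leq C\,\cE_i$ once $C_2$ is large. Let $i>L+1$, assume \eqref{e:claim} for smaller indices, and set $j=i-L-1$.

Suppose that $a_i>B_i$. Then $a_i>B_j/2$, so \eqref{e:r2} gives $A\,\cE_j\geq B_j/4$. By \eqref{e:r3},
\[
a_i\leq a_{i-1}-\frac{c_0}{16}\,B_j^2+C_0\,\theta\,C_1^2\,B_j^2\leq B_{i-1}-\frac{c_0}{32}\,B_{i-1}\,B_i=B_i\,.
\]
This is a contradiction, so $a_i\leq B_i$. Now \eqref{e:slave} gives
\[
\cE_i\leq C_0\,B_i+\tfrac14\,C_1\,B_{i-L_0}\leq C_1\,B_i\,.
\]
This proves \eqref{e:claim}. Using \eqref{e:step} for the last $L+1$ steps, we get
\begin{equation}\label{e:tightdecay}
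\cE_i\leq C\,\min\Big\{\cE_0\,,\ \frac1{i+1}\Big\}\qquad\text{for all }i\leq J+1\text{ with }t_i<T\,.
\end{equation}
The constant does not depend on $J$. If $\eps_3$ is small, then the right side is at most $\eps_*$. By induction on $J$, \eqref{e:tightdecay} holds up to and including the first index that is not tight. If there is no such index, it holds whenever $t_i<T$.

\noindent\textbf{Step 2: The remaining indices.}
Let $J'$ be the first index that is not tight, and set $E=\cE_{J'}$. By \eqref{e:tightdecay}, $E\leq C\,\cE_0$ and $J'+1\leq C/E$. Apply (2) in Proposition \ref{p:life} at $(p,t_{J'})$. Each later $j$ with $t_j<T$ has $\cE_j\leq C\,E^{1/3}$ and
\[
j+1\leq J'+1+C\log(1/E)\leq C/E\,.
\]
So $E\leq C\min\{\cE_0,1/(j+1)\}$, and the theorem follows.
\end{proof}

\subsection{Canonical neighborhoods}

\begin{proof}[Proof of Theorem \ref{t:alt}]
Suppose that (B) fails. This is exactly ($\star$) with $V=\overline{B_0(p,r_0)}$. So Theorem \ref{t:decay} applies when $\delta$ is small. By (1) in Proposition \ref{p:life}, $T\leq t_j+2\,\ell_j$ whenever $t_j<T$. Hence the intervals $[t_j,t_{j+1}]$ cover $[0,T)$.

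For $t\in[t_j,t_{j+1}]$ with $j\geq1$, we have $\cE(p,t)\leq C\,\cE_{j-1}$ and $\log(2+S(p,t))\leq C\,j$. On $[t_0,t_1]$, (P) shows that $(p,t)$ is the center of an arbitrarily good neck when $\delta$ is small. Thus $\cE(p,t)$ tends to zero uniformly in $t$ as $\delta\to0$, and
\[
\cE(p,t)\leq C\,\big(\log(2+S(p,t))\big)^{-1/3}\,.
\]
This gives \eqref{e:HI}. Each $(p,t)$ is admissible, so Proposition \ref{p:life} gives
\[
(T-t)\,S(p,t)\leq\big(1+K\,\cE(p,t)\big)\,\frac m2\,.
\]
This gives \eqref{e:type I}\negthinspace\footnote{That is, the bound $(T-t)\,S\leq(1+\eps)\,\frac m2$ of Theorem \ref{t:main}.} and its improvement when $S$ is large.

It remains to check the quality of the necks. Take a sequence of such flows and times $t\in[t_j,t_{j+1}]$, with $\delta\to0$ or $S(p,t)\to\infty$. We must show that a subsequence of the rescaled pointed slices converges smoothly to $\RR^k\times N$.

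If $j$ stays bounded, then $\delta\to0$, and this follows from (P) applied at time $0$. If $j\to\infty$, then $\cE_{j-i}\to0$ for each fixed $i\geq1$. Apply (P) at time $t_{j-i}$. By \eqref{e:embed}, the limit of the rescaled slices at time $t$ contains an isometric copy of $B^k_r\times N$, centered at the base point, with $r\geq2^{i/2}$. Since $i$ is arbitrary, the limit is $\RR^k\times N$.
\end{proof}

The last lemma shows that no other part of the manifold can enter a region where the necks persist.

\begin{Lem}\label{l:enter}
The following holds for all large $A$. Suppose that each $q\in\partial B_0(p,2A)$ has $\ell(q,0)\leq2$, and that its sequence of scales has $\cE_j\leq\eps_1$ and covers $[0,T)$. If $\int d_0(p,\cdot)\,d\nu_{z,t;0}\leq A$, then $z\in B_0(p,2A)$.
\end{Lem}

\begin{proof}
Let $u$ solve the heat equation with initial value $\min\{d_0(p,\cdot),2A\}$. By Lemma \ref{l:track}, $u\geq2A-C$ on $\partial B_0(p,2A)\times[0,T)$. The maximum principle gives the same bound on the complement of the ball. Since $u(z,t)\leq A<2A-C$, the point $z$ lies in the ball.
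\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $\delta$ is small, then each $q\in\overline U$ is the center of an arbitrarily good neck at time $0$, with $\ell(q,0)$ close to one. These necks are essential. Apply Theorem \ref{t:alt} at each such $q$, with $\Lambda=2n$. Case (B) would give an essential neck that satisfies the hypotheses of Proposition \ref{p:cap}, which is impossible. So (A) holds at every $q\in\overline U$. The Type I bound at $(p,0)$ gives $T\leq1+\eps$. The last claim is Lemma \ref{l:enter} with $A=\frac1{2\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sing}]
Translate and rescale the flow so that $(p_i,t_i)$ becomes a point $(p,0)$ with $\ell=1$. Apply Theorem \ref{t:alt}, with $\eps=\eps_0$, at all points of $\overline{B_0(p,2A)}$.

Suppose that, for some $\Lambda$ and arbitrarily large $i$, case (B) fails at all of these points. Then (A) holds on the ball, and Lemma \ref{l:enter} shows that $P_i$ lies over the ball. This gives (1).

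Otherwise, for each $\Lambda$, case (B) occurs for all large $i$. A diagonal sequence with $\Lambda\to\infty$ gives the necks in (2). By Proposition \ref{p:cap}, they are not essential and their cross-sections bound. These cross-sections are isotopic to the ones at $(p_i,t_i)$, so this cannot happen when the latter are essential.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ancient}]
Fix a time $t$, and apply Theorem \ref{t:main} starting at $t_i$. Letting $i\to\infty$ shows that $(p,t)$ is the center of an $\eps$-neck for every $\eps>0$. Thus each time slice is a round cylinder over $N$, and the flow is the shrinking cylinder by uniqueness, \cite{CZ}.
\end{proof}

\begin{thebibliography}{CHH}

\bibitem[AIK]{AIK} S. Angenent, J. Isenberg and D. Knopf, \emph{Degenerate neckpinches in Ricci flow}, J. Reine Angew. Math. 709 (2015).

\bibitem[B1]{B1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

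\bibitem[B2]{B2} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[BL1]{BL1} R. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

\bibitem[BL2]{BL2} R. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.

\bibitem[BW]{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).

\bibitem[CL]{CL} P.-Y. Chan and Y. Lai, \emph{Uniqueness of the Bryant soliton via the positive mass theorem}, arXiv:2611.31081.

\bibitem[CTY]{CTY} A. Chau, L.-F. Tam and C. Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011).

\bibitem[CZ]{CZ} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

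\bibitem[CHH]{CHH} K. Choi, R. Haslhofer and O. Hershkovits, \emph{Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness}, Acta Math. 228 (2022).

\bibitem[C]{C} T.H. Colding, \emph{Ricci curvature and volume convergence}, Ann. of Math. 145 (1997).

\bibitem[CIM]{CIM} T.H. Colding, T. Ilmanen and W.P. Minicozzi II, \emph{Rigidity of generic singularities of mean curvature flow}, Publ. Math. IH\'ES 121 (2015).

\bibitem[CM1]{CM1} T.H. Colding and W.P. Minicozzi II, \emph{Singularities of Ricci flow and diffeomorphisms}, Publ. Math. IH\'ES (2025).

\bibitem[CM2]{CM2} T.H. Colding and W.P. Minicozzi II, \emph{Estimates for the extinction time for the Ricci flow on certain $3$-manifolds and a question of Perelman}, J. Amer. Math. Soc. 18 (2005).

\bibitem[FL1]{FL1} H. Fang and Y. Li, \emph{Strong uniqueness of tangent flows at cylindrical singularities in Ricci flow}, arXiv:2510.20320.

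\bibitem[FL2]{FL2} H. Fang and Y. Li, \emph{On the rigidity of generalized cylinders}, arXiv:2611.33641.

\bibitem[GZ]{GZ} H.-L. Gu and X.-P. Zhu, \emph{The existence of type II singularities for the Ricci flow on $S^{n+1}$}, Comm. Anal. Geom. 16 (2008).

\bibitem[H1]{H1} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem[H2]{H2} R. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II, International Press, 1995.

\bibitem[HN]{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\epsilon$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).

\bibitem[I]{I} T. Ivey, \emph{Ricci solitons on compact three-manifolds}, Differential Geom. Appl. 3 (1993).

\bibitem[KW]{KW} J. Kazdan and F. Warner, \emph{Curvature functions for compact $2$-manifolds}, Ann. of Math. 99 (1974).

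\bibitem[Li]{Li} Y. Li, \emph{Strong uniqueness of generalized cylindrical tangent flows}, arXiv:2611.41106.

\bibitem[LW]{LW} Y. Li and B. Wang, \emph{Rigidity of the round cylinders in Ricci shrinkers}, J. Differential Geom. 127 (2024).

\bibitem[LZ]{LZ} Y. Li and W. Zhang, \emph{On the rigidity of Ricci shrinkers}, arXiv:2305.06143.

\bibitem[Lu]{Lu} P. Lu, \emph{A local curvature bound in Ricci flow}, Geom. Topol. 14 (2010).

\bibitem[MZ]{MZ} F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998).

\bibitem[MR]{MR} M. Min-Oo and E. Ruh, \emph{Comparison theorems for compact symmetric spaces}, Ann. Sci. \'Ecole Norm. Sup. 12 (1979).

\bibitem[P1]{P1} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[P2]{P2} G. Perelman, \emph{Finite extinction time for the solutions to the Ricci flow on certain three-manifolds}, arXiv:math/0307245.

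\bibitem[S]{S} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. 30 (1989).

\end{thebibliography}

\end{document}
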